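# Deciding Equivalence of Deterministic Pushdown Automata over Infinite Alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pushdown register automata read words whose letters carry names from an infinite set. They keep names in registers and on the stack, and compare them for equality. Language equivalence and bisimilarity are undecidable for these automata, and the known procedures for deterministic ones require the two stacks to move in step. We prove that equivalence is decidable for all deterministic pushdown register automata, which extends Sénizergues's theorem to infinite alphabets. The proof is a many-one reduction to finite alphabets: two unambiguous automata whose rules have at most $w$ variables are equivalent as soon as they agree on the words over $12w$ names. The method also decides equivalence of deterministic pushdown register transducers. Finally, it shows that universality, inclusion and equivalence of unambiguous register automata are PSPACE-complete, improving the known EXPTIME bound.

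## 1 Introduction

Register automata [9] model programs that handle values from an unbounded domain, such as addresses, identifiers or keys. These values, called *names*, can be stored, copied and tested for equality. Adding a stack gives *pushdown register automata* [4, 12], which model recursive procedures with names as parameters and local variables. For instance, such an automaton can check that a program releases its locks in the reverse of the order in which it acquired them.

A basic verification problem is *equivalence*: do two automata accept the same language? Over finite alphabets, Sénizergues [17] proved it decidable for deterministic pushdown automata. Extensions of this theorem are delicate. Equivalence of higher-order recursion schemes has recently been shown undecidable [23]. With names, universality is undecidable for nondeterministic automata without a stack [14], and bisimilarity is undecidable even when the input dictates the stack operations [11].

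Two approaches give positive results with names. The first applies to deterministic automata that push and pop at the same moments, so that one can form their product [13]. The second applies to *unambiguous* automata without a stack. There the upper bound has dropped from 2EXPSPACE [10] to 2EXPTIME [1] and then to EXPTIME [3], against a PSPACE lower bound. Neither approach handles two independent stacks. To our knowledge, the decidability of equivalence for deterministic pushdown register automata has remained open.

We prove that this problem is decidable. If two unambiguous automata differ, then they differ on a word with at most $12w$ distinct names, where $w$ bounds the number of variables in a rule. The resulting reduction to finite alphabets is polynomial in the size of the automata and singly exponential in $w$. As a second contribution, we close the complexity gap for unambiguous register automata.

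The starting point is an idea that Echenim, Iosif and Peltier use for entailments in separation logic [7], building on [6]. A formula that is *restricted*, meaning roughly that it has no disequations between anonymous locations, stays true when dangling locations are merged. It therefore suffices to examine generic models, in which these locations are pairwise distinct. Generic models follow the tree structure of a derivation, and this permits a reduction to a problem already known to be decidable.

Automata do test disequations. We remove them by writing a language as a *signed sum* of restricted constraints, whose generic models follow the tree structure of a run. The signs create a difficulty that is absent from [7], since terms might cancel when only a few names are available. Our main technical result, Lemma 12, shows that they do not.

## 2 Definitions

We write $[n]=\{1,\dots,n\}$ and fix a countably infinite set $\mathbb A$ of names. A *valuation* of a finite set $X$ is a map $v:X\to\mathbb A$. Valuations of $[n]$ are identified with tuples in $\mathbb A^n$. A function $f:\mathbb A^X\to\mathbb Q$ is *invariant* if $f(\gamma\circ v)=f(v)$ for all $v$ and all permutations $\gamma$ of $\mathbb A$.

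A *signature* $\Sigma$ is a finite set of symbols with arities. For a set $X$, let $\Sigma[X]$ be the set of expressions $a(x_1,\dots,x_m)$ with $a\in\Sigma$ of arity $m$ and $x_i\in X$. A *word* is an element of $\Sigma[\mathbb A]^*$. Erasing its names leaves its *skeleton* $t\in\Sigma^*$. The argument positions of $t$ are its *slots*, numbered $1,\dots,n$ from left to right. For $s\in\mathbb A^n$, the word $t[s]$ has skeleton $t$ and carries $s_i$ in slot $i$.

**Definition 1.** A *pushdown register automaton* (PDRA) $\mathcal A$ consists of:

- signatures $\Sigma,Q,\Gamma$ of input, state and stack symbols;
- initial symbols $q_0\in Q$ and $Z_0\in\Gamma$ of arity $0$, and a set $F\subseteq Q$ of final symbols;
- finitely many *rules* $(p,Z,\alpha,q,\beta,g)$.

Each rule has a finite set $X$ of variables, with $p,q\in Q[X]$, $Z\in\Gamma[X]$, $\alpha\in\Sigma[X]\cup\{\varepsilon\}$ and $\beta\in\Gamma[X]^*$. Every variable occurs exactly once in $(p,Z,\alpha,q,\beta)$. The *guard* $g$ is a Boolean combination of equations between variables of $X$.

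The *width* of $\mathcal A$ is the least $w\ge1$ that bounds all arities and the number of variables of each rule.

Copying a name is expressed by an equation in the guard. A variable of $q$ or $\beta$ that the guard does not determine is guessed.

A *transition* is a rule together with a valuation $v$ satisfying its guard. It reads $v(\alpha)$ and leads from a configuration $(v(p),v(Z)\omega)$ to $(v(q),v(\beta)\omega)$. A *run* is a finite sequence of consecutive transitions starting at $(q_0,Z_0)$. It is *accepting for $u$* if it reads $u$ and ends in a state whose symbol is final, and no proper prefix of it has both properties. The last clause only discards trailing $\varepsilon$-moves. The language $L(\mathcal A)$ consists of the words that have an accepting run.

**Definition 2.** A PDRA is:

1. *unambiguous* if every word has at most one accepting run;
2. *deterministic* if any two distinct transitions with the same source state and the same popped entry both read letters, and these letters differ;
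3. a *register automaton* if it has no $\varepsilon$-rules and every rule replaces $Z_0$ by $Z_0$.

Deterministic automata are unambiguous because, of two runs reading the same word, one is a prefix of the other.

Some definitions allow constants or undefined registers. Constants can be supplied by an extra first letter and then kept in the state, and the undefined value is a constant barred from the rest of the input. This polynomial translation preserves determinism, unambiguity and language inclusion.

For a finite set $K\subseteq\mathbb A$, let $\mathcal A|_K$ be the ordinary pushdown automaton with states $Q[K]$, alphabets $\Sigma[K]$ and $\Gamma[K]$, and the transitions of $\mathcal A$ that use only names in $K$. It inherits determinism and unambiguity from $\mathcal A$.

**Proposition 3.** If $\mathcal A$ is unambiguous, then an accepting run for $u$ uses only names occurring in $u$. Hence $L(\mathcal A|_K)=L(\mathcal A)\cap\Sigma[K]^*$.

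*Proof.* Suppose the run uses a name absent from $u$. Exchanging it with a name absent from the run gives a second accepting run for $u$. ∎

## 3 Decidable Equivalence Problems

Table 1 summarizes the situation over infinite alphabets. Its last line is our main result.

**Table 1.** Comparing automata over infinite alphabets.

| Reference | Automata | Stack | Problem | Status |
|---|---|---|---|---|
| [14] | nondeterministic | none | universality | undecidable |
| [11] | nondeterministic | input-driven | bisimilarity | undecidable |
| [13] | deterministic | input-driven | equivalence | decidable |
| [3] | unambiguous | none | equivalence | in EXPTIME |
| Theorem 17 | unambiguous | none | equivalence | PSPACE-complete |
| Theorem 17 | unambiguous | arbitrary | universality | decidable |
| Theorem 14 | deterministic | arbitrary | equivalence | decidable |

Our reductions end in the following known results.

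**Theorem 4.** Over finite alphabets:

1. Equivalence of deterministic pushdown automata is decidable [17], in primitive recursive time [18].
2. Equivalence of deterministic pushdown transducers with outputs in a free group, and hence in a free monoid, is decidable [16].
3. It is decidable whether an unambiguous context-free grammar and a finite automaton define the same language [15].
4. Whether two $\varepsilon$-free finite automata have the same number of accepting paths on every word is decidable in $\mathrm{NC}^2$ [21]. In particular, equivalence of unambiguous finite automata of size $N$ is decidable in space $O(\log^2N)$.

Our acceptance convention converts to the usual ones by textbook constructions. For item 3, the automaton guesses which letter is the last, and empties its stack at the first final state reached afterwards. The triple construction then gives an unambiguous grammar.

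A single run of a PDRA can be imitated with a number of names linear in the width [12]. One might hope to treat equivalence in the same way, by merging the names of a distinguishing word while preserving the runs of both automata. In general, two runs cannot be preserved together.

**Example 5.** For sequences of names, write $x\triangleright y$ if $x=x'b$, the name $b$ does not occur in $x'$, and $y$ is the reverse of $x'$. A deterministic PDRA checks this on input $x\#y\#$. It pushes $x$, pops $b$ into a register, and matches $y$ against the stack while comparing each name with $b$.

On input $x_0\#x_1\#\cdots\#x_m\#$, let $\mathcal A_m$ check $x_i\triangleright x_{i+1}$ for even $i<m$, and let $\mathcal B_m$ do so for odd $i<m$. Their width does not depend on $m$. Some word is accepted by both, and in every such word the last names of $x_0,\dots,x_{m-1}$ are pairwise distinct. So the two accepting runs together need $m$ names. ∎

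## 4 Reducing Infinite to Finite Alphabets

In view of Example 5, we analyse each automaton separately. For a fixed skeleton, we show that the characteristic function of the language lies in a vector space that depends only on the width and on the number of slots. The difference of two characteristic functions lies in the same space. We then show that a nonzero function in this space remains nonzero when restricted to a small set of names.

### 4.1 Restricted Constraints and Generic Models

Borrowing the term from [7], we call a conjunction of equations a *restricted constraint*. A restricted constraint on a finite set $X$ amounts to a partition $\pi$ of $X$. Its characteristic function is

$$\delta_\pi(v)=\begin{cases}1&\text{if $v$ is constant on every block of $\pi$,}\\0&\text{otherwise.}\end{cases}$$

A *generic model* $v_\pi$ assigns one name to each block, using different names for different blocks. The models of the constraint are exactly the images $\gamma\circ v_\pi$ under arbitrary maps $\gamma:\mathbb A\to\mathbb A$. The next fact is familiar from the theory of partition algebras [8].

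**Lemma 6.** Every invariant function on $\mathbb A^X$ is a linear combination of the functions $\delta_\pi$.

*Proof.* Every valuation is the image of some $v_\pi$ under a permutation, so an invariant function is determined by its values on the $v_\pi$. Now $\delta_\sigma(v_\pi)=1$ iff $\sigma$ refines $\pi$. For a linear order extending refinement, the matrix $(\delta_\sigma(v_\pi))$ is triangular with unit diagonal. It is therefore invertible. ∎

**Definition 7.** Two distinct blocks of a partition of $[n]$ *cross* if there are $i_1<i_2<i_3<i_4$ with $i_1,i_3$ in one block and $i_2,i_4$ in the other. Let $\mathcal P_r(n)$ be the set of partitions of $[n]$ whose blocks can be distributed over $r$ *pages* so that no two blocks on the same page cross. Let $\mathcal V_r(n)$ be the rational vector space of functions on $\mathbb A^n$ spanned by $\{\delta_\pi\mid\pi\in\mathcal P_r(n)\}$.

All functions in $\mathcal V_r(n)$ are invariant.

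### 4.2 Transforming the Runs

Fix a PDRA $\mathcal A$ of width at most $w$. The *scheme* of a run is its sequence of rules. The scheme determines the skeleton of the word read, which step pops each pushed entry, and whether the run is accepting.

Consider a scheme $S$ with $T$ steps, reading a skeleton $t$ with $n$ slots. Rename the variables so that the steps have disjoint variable sets $X_1,\dots,X_T$, and let $X$ be their union. Identify the variables of the input letters with the slots, so that $[n]\subseteq X$. The *links* of $S$ are the equations that identify, argument by argument:

- the target state of each step with the source state of the next step;
- each pushed entry with the entry named by the step that pops it, if there is such a step.

The runs with scheme $S$ correspond bijectively to the valuations of $X$ that satisfy all links and guards. Call a partition of $X$ *local* if it is generated by the links and by some further equations, each between two variables of the same step.

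**Lemma 8.** The restriction to $[n]$ of a local partition $\theta$ belongs to $\mathcal P_{3w}(n)$.

*Proof.* Let $H$ be the graph on $[T]$ that joins consecutive steps, and joins the step pushing an entry to the step popping it.

There are no edges $\{a,c\}$ and $\{b,d\}$ with $a<b<c<d$. Indeed, neither edge could join consecutive steps. The entry pushed at $b$ would then lie above the entry pushed at $a$, and would have to be popped first.

Thus $H$ is outerplanar and has a tree decomposition with bags of size at most $3$. For $T\ge3$, extend $H$ to a triangulation of the polygon $1,\dots,T$ and take the triangles as bags. For $T<3$, one bag suffices.

The *trace* of a class $C$ of $\theta$ is $\mathrm{tr}(C)=\{j\mid C\cap X_j\neq\emptyset\}$. It is connected in $H$, since each generating equation stays within a step or follows an edge. Hence the nodes whose bags meet $\mathrm{tr}(C)$ form a subtree of the decomposition. Each step belongs to at most $w$ traces, so each node belongs to at most $3w$ of these subtrees.

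Root the decomposition and process the classes by nondecreasing depth of the top nodes of their subtrees. An earlier subtree that meets the current one contains its top node, so there are at most $3w-1$ such subtrees. We can therefore assign $3w$ pages greedily so that classes on the same page have disjoint subtrees, and hence disjoint traces.

Suppose that two classes $C,C'$ on the same page cross within $[n]$. Slots are read in order and the traces are disjoint. Up to exchanging $C$ and $C'$, there are therefore steps $a<b<c<d$ with $a,c\in\mathrm{tr}(C)$ and $b,d\in\mathrm{tr}(C')$.

A path from $c$ to $a$ within $\mathrm{tr}(C)$ avoids $b$ and $d$. It thus has an edge $\{x,y\}$, with $x<y$, that has one end inside the interval $(b,d)$ and the other outside $[b,d]$. Exactly one of $b,d$ lies in $(x,y)$. A path from $b$ to $d$ within $\mathrm{tr}(C')$ avoids $x$ and $y$, so one of its edges has one end inside $(x,y)$ and the other outside $[x,y]$. This edge crosses $\{x,y\}$, a contradiction. ∎

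The second part of the next lemma is needed only for transducers.

**Lemma 9.** Let $K\subseteq\mathbb A$ be finite and nonempty. For $s\in K^n$, let $N_S(s)$ be the number of runs with scheme $S$ that use only names in $K$ and read $t[s]$.

1. $N_S$ agrees on $K^n$ with a function in $\mathcal V_{3w}(n)$.
2. For $x\in X$ and $b\in K$, let $N_{S,x}(s,b)$ count those runs that, in addition, give $x$ the value $b$. Then $N_{S,x}$ agrees on $K^{n+1}$ with a function in $\mathcal V_{3w+1}(n+1)$.

*Proof.* The characteristic function of the guard of step $j$ is invariant. By Lemma 6, it is a linear combination of restricted constraints on $X_j$. Multiply these combinations together and with the characteristic function of the links. This expresses the characteristic function of the set of runs with scheme $S$ as $\sum_\theta c_\theta\delta_\theta$, where $\theta$ ranges over local partitions.

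Let $\pi$ be the restriction of such a $\theta$ to $[n]$, and let $d$ be the number of classes of $\theta$ that contain no slot. For $s\in K^n$,

$$\sum_{v\in K^X,\ v|_{[n]}=s}\delta_\theta(v)=|K|^d\,\delta_\pi(s).$$

Lemma 8 gives $\pi\in\mathcal P_{3w}(n)$, which proves item 1.

For item 2, add a new slot $n+1$ to the class of $x$ and use the same formula. In the resulting partition of $[n+1]$, every block except the one containing $n+1$ is a block of $\pi$. Give that block a page of its own. ∎

**Lemma 10.** Let $\mathcal A$ be unambiguous, and let $t$ be a skeleton with $n$ slots. The characteristic function $\chi_{\mathcal A,t}$ of $\{s\in\mathbb A^n\mid t[s]\in L(\mathcal A)\}$ belongs to $\mathcal V_{3w}(n)$.

*Proof.* Take a set $K$ of $n+1$ names. Let $\mathcal S$ be the set of schemes of the accepting runs for the words $t[s]$ with $s\in K^n$. This set is finite, by unambiguity.

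For $s\in K^n$ we have
$$\chi_{\mathcal A,t}(s)=\sum_{S\in\mathcal S}N_S(s).$$
Indeed, every run counted on the right is accepting for $t[s]$, and there is at most one such run. If it exists, it is counted, by Proposition 3.

By Lemma 9, $\chi_{\mathcal A,t}$ agrees on $K^n$ with some $f\in\mathcal V_{3w}(n)$. Both functions are invariant, and every tuple in $\mathbb A^n$ can be permuted into $K^n$. Hence $\chi_{\mathcal A,t}=f$. ∎

### 4.3 Separating Restricted Constraints with Few Names

Over a fixed finite set of names, the functions $\delta_\pi$ become linearly dependent as $n$ grows. We show that this does not happen if the number of pages is bounded.

The case of one page is classical and follows from Tutte's work on the matrix of chromatic joins [20]. Giving each page its own names and comparing leading terms is modelled on the treatment of secant ideals in [19]. To obtain suitable leading terms, we divide by a power of $4$ and compute modulo $2$.

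Let $G=\{-1,1\}^2$, with coordinate functions $\xi$ and $\eta$. The integer combinations of $1,\xi,\eta,\xi\eta$ form a ring $R$ of functions on $G$. For $f\in R$, the mean
$$\tau(f)=\tfrac14\sum_{p\in G}f(p)$$
is the coefficient of $1$ in $f$, and is therefore an integer. Put
$$\mathsf o=\xi+\eta,\qquad \mathsf c=\xi+\xi\eta.$$

**Lemma 11.** For integers $a,b\ge0$, the number $\tau(\mathsf o^a\mathsf c^b)$ is odd iff $a=b\le1$.

*Proof.* We have $\mathsf o^2=2+2\xi\eta$ and $\mathsf c^2=2+2\eta$. If $a\ge2$ or $b\ge2$, the product lies in $2R$ and its mean is even. The remaining cases are $\tau(1)=1$, $\tau(\mathsf o)=\tau(\mathsf c)=0$, and $\tau(\mathsf{oc})=\tau(1+\xi+\eta+\xi\eta)=1$. ∎

**Lemma 12.** Let $r\ge1$ and $|K|=4r$. For every $n$, the restrictions to $K^n$ of the functions $\delta_\pi$, for $\pi\in\mathcal P_r(n)$, are linearly independent over $\mathbb Q$. Consequently, a function in $\mathcal V_r(n)$ that vanishes on $K^n$ vanishes everywhere.

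*Proof.* Identify $K$ with $[r]\times G$. We construct one linear functional for each $\pi\in\mathcal P_r(n)$, and show that the resulting square matrix is invertible.

*The functionals.* For each $\pi\in\mathcal P_r(n)$, fix a distribution of its blocks over pages as in Definition 7. Let $\ell(i)$ be the page of the block containing $i$. Let $\mathrm{Min}$ and $\mathrm{Max}$ be the sets of minima and maxima of the blocks of $\pi$. Define

$$f_i=\begin{cases}\mathsf{oc}&i\in\mathrm{Min}\cap\mathrm{Max},\\ \mathsf o&i\in\mathrm{Min}\setminus\mathrm{Max},\\ \mathsf c&i\in\mathrm{Max}\setminus\mathrm{Min},\\ 1&\text{otherwise.}\end{cases}$$

For $h:K^n\to\mathbb Q$, let

$$\Lambda_\pi(h)=\sum_{p_1,\dots,p_n\in G}\ \prod_{i=1}^n f_i(p_i)\cdot h\big((\ell(1),p_1),\dots,(\ell(n),p_n)\big).$$

For $\pi,\sigma\in\mathcal P_r(n)$, put $M(\pi,\sigma)=4^{-|\sigma|}\Lambda_\pi(\delta_\sigma)$, where $|\sigma|$ is the number of blocks of $\sigma$.

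If $\ell$ is not constant on some block of $\sigma$, then $M(\pi,\sigma)=0$. Otherwise the sum factors over the blocks of $\sigma$, and

$$M(\pi,\sigma)=\prod_{B\in\sigma}\tau\big(\mathsf o^{|B\cap\mathrm{Min}|}\,\mathsf c^{|B\cap\mathrm{Max}|}\big).$$

So $M$ is an integer matrix. By Lemma 11, $M(\pi,\sigma)$ is odd exactly when every block $B$ of $\sigma$ satisfies

$$\ell\text{ is constant on }B\qquad\text{and}\qquad|B\cap\mathrm{Min}|=|B\cap\mathrm{Max}|\le1.\tag{$*$}$$

In particular, $M(\pi,\pi)$ is odd.

*The order.* Let $\mathrm{pr}_\sigma(j)$ be the largest element smaller than $j$ in the $\sigma$-block of $j$, or $0$ if there is none. The function $\mathrm{pr}_\sigma$ determines $\sigma$ and takes each nonzero value at most once. Define

$$\mathrm{sp}(\sigma)=\sum_{B\in\sigma}(\max B-\min B).$$

Order the partitions linearly by comparing the tuples
$$\big(|\sigma|,\ \mathrm{sp}(\sigma),\ -\mathrm{pr}_\sigma(1),\dots,-\mathrm{pr}_\sigma(n)\big)$$
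lexicographically. We claim that if $M(\pi,\sigma)$ is odd and $\sigma\ne\pi$, then $\sigma>\pi$.

By $(*)$, the $|\pi|$ elements of $\mathrm{Min}$ lie in different blocks of $\sigma$. Thus $|\sigma|\ge|\pi|$, and we are done unless equality holds.

Assume $|\sigma|=|\pi|$. Each block $B$ of $\sigma$ then contains exactly one element $a_B$ of $\mathrm{Min}$ and exactly one element $b_B$ of $\mathrm{Max}$. Since $\min B\le a_B$ and $\max B\ge b_B$,

$$\mathrm{sp}(\sigma)\ \ge\ \sum_{B\in\sigma}(b_B-a_B)\ =\ \mathrm{sp}(\pi).$$

Again we are done unless equality holds. In that case $\min B=a_B$ and $\max B=b_B$ for all $B$, so $\sigma$ and $\pi$ have the same block minima and the same block maxima.

Let $j$ be the least position with $\mathrm{pr}_\pi(j)\neq\mathrm{pr}_\sigma(j)$, and write $i=\mathrm{pr}_\pi(j)$ and $i'=\mathrm{pr}_\sigma(j)$. Both are nonzero because the minima agree. As $i'$ is not a block maximum in $\sigma$, it is not one in $\pi$, so $i'=\mathrm{pr}_\pi(j')$ for some $j'$.

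We have $j'\neq j$, because $i'\neq i$. If $j'<j$, the choice of $j$ gives $\mathrm{pr}_\sigma(j')=i'=\mathrm{pr}_\sigma(j)$, which is impossible. Hence $j'>j$.

Suppose $i<i'$. Then $i<i'<j<j'$, where $i,j$ share a block of $\pi$ and so do $i',j'$. These blocks are distinct, since $i$ and $j$ are consecutive in theirs. They therefore cross. But $i'$ and $j$ share a block of $\sigma$, so $(*)$ gives $\ell(i')=\ell(j)$. Two crossing blocks of $\pi$ would then lie on the same page, a contradiction.

Thus $i'<i$, which means $\sigma>\pi$ and proves the claim.

*Conclusion.* Modulo $2$, the matrix $M$ is triangular with unit diagonal. Its determinant is odd, so $M$ is invertible over $\mathbb Q$. If $\sum_\sigma c_\sigma\delta_\sigma$ vanishes on $K^n$, then applying $\Lambda_\pi$ gives
$$\sum_\sigma M(\pi,\sigma)\,4^{|\sigma|}c_\sigma=0\qquad\text{for every }\pi\in\mathcal P_r(n).$$
Hence all $c_\sigma$ are zero. ∎

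### 4.4 Transforming Equivalences

**Theorem 13.** Let $\mathcal A$ and $\mathcal B$ be unambiguous PDRA of width at most $w$ over the same input signature, and let $|K|=12w$. Then

$$L(\mathcal A)=L(\mathcal B)\iff L(\mathcal A|_K)=L(\mathcal B|_K).$$

Moreover, if a word distinguishes $\mathcal A$ from $\mathcal B$, then so does a word over $K$ with the same skeleton.

*Proof.* Suppose that $t[s]$ is accepted by exactly one of the automata, where $t$ has $n$ slots. By Lemma 10, $\chi_{\mathcal A,t}-\chi_{\mathcal B,t}$ is a nonzero element of $\mathcal V_{3w}(n)$. By Lemma 12, it is nonzero at some $s'\in K^n$, so $t[s']$ distinguishes the automata. The stated equivalence now follows from Proposition 3. ∎

The number of names is optimal up to a constant factor. An automaton of width $w$ can accept just the one-letter words that carry $w$ distinct names, and over fewer names it accepts nothing.

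Our main theorem follows.

**Theorem 14.** Equivalence of deterministic pushdown register automata is decidable, in primitive recursive time. An instance of size $N$ and width $w$ reduces, in time $N^{O(1)}\cdot2^{O(w\log w)}$, to one instance of equivalence of deterministic pushdown automata over a finite alphabet.

*Proof.* Take $|K|=12w$. Construct $\mathcal A|_K$ and $\mathcal B|_K$ by testing at most $(12w)^w$ valuations for each rule. Both automata are deterministic. Apply Theorem 13 and Theorem 4(1). ∎

For each fixed width, the problem is thus polynomial-time equivalent to its finite-alphabet counterpart.

The theorem extends to the nominal setting of [2], where states, letters and stack entries may have symmetries, as unordered pairs of names do.

**Corollary 15.** Equivalence is decidable for deterministic equivariant pushdown automata whose states and alphabets are orbit-finite sets over $(\mathbb A,=)$.

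*Proof.* Every orbit is the image of the set of $m$-tuples of distinct names, for some $m$, under an equivariant map $e$ such that the least support of $e(\bar a)$ consists of the names in $\bar a$ [2]. Introduce a symbol of arity $m$ for each orbit, using the same input symbols for both automata.

Consider the triples formed by a new state, a new stack entry, and a new letter or $\varepsilon$. In each of their finitely many orbits, choose a representative. If its image under $e$ has a transition, choose a preimage of the target state and of the pushed word. By equivariance and determinism, this preimage uses only names of the representative.

A permutation fixing the representative fixes each of its names, so the choice extends equivariantly to the whole orbit. It is described by one rule. We obtain a deterministic PDRA for $e^{-1}(L)$, where $L$ is the original language. Since $e$ is surjective, Theorem 14 decides equivalence of the original automata. ∎

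### 4.5 Transducers and Unambiguous Automata

A *deterministic pushdown register transducer* is a deterministic PDRA in which each rule also carries an output word in $\Omega[X]^*$, where $\Omega$ is an output signature and $X$ is the variable set of the rule. It maps an accepted word to the concatenation of the outputs along its accepting run.

**Theorem 16.** It is decidable whether two deterministic pushdown register transducers compute the same partial function.

*Proof.* Let $w$ bound their widths. Fix an input skeleton $t$ with $n$ slots, an output skeleton $t'$, and a slot $m$ of $t'$, if it has any. For each transducer, consider the characteristic functions of these two properties:

- of $s$: the word $t[s]$ is accepted and its output has skeleton $t'$;
- of $(s,b)$: the same holds, and slot $m$ of the output carries $b$.

As $t,t',m$ vary, these functions determine the transduction.

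A scheme determines the output skeleton and the variable $x$ that supplies slot $m$. Repeat the proof of Lemma 10, summing $N_S$ or $N_{S,x}$ over only those schemes whose output skeleton is $t'$. By Lemma 9, the two functions lie in $\mathcal V_{3w+1}(n)$ and $\mathcal V_{3w+1}(n+1)$, respectively.

By Lemma 12, the transducers are therefore equivalent iff their restrictions to $12w+4$ names are. Apply Theorem 4(2). ∎

In the last result, as in the entailments of [7], the left-hand side need not satisfy the hypothesis placed on the right-hand side. We enforce it by adding fields to the letters, a standard device for automata (see [1]).

**Theorem 17.**

1. Given an arbitrary register automaton $\mathcal A$ and an unambiguous PDRA $\mathcal B$, it is decidable whether $L(\mathcal A)\subseteq L(\mathcal B)$. In particular, universality of unambiguous PDRA is decidable.
2. If $\mathcal B$ is also a register automaton, this problem is in PSPACE. Universality, inclusion and equivalence of unambiguous register automata, with guessing allowed, are PSPACE-complete.

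*Proof.* Let $\Sigma'$ have one symbol for each rule of $\mathcal A$, with one argument for each variable of that rule. A letter of $\Sigma'[\mathbb A]$ is then a rule with a valuation. Let $h$ map it to the corresponding input letter.

The accepting runs of $\mathcal A$, viewed as words over $\Sigma'$, are recognized by a deterministic register automaton $\mathcal A'$. Making $\mathcal B$ ignore the added fields gives an unambiguous automaton $\mathcal B'$ for $h^{-1}(L(\mathcal B))$. Let $\mathcal C$ be the product of $\mathcal A'$ and $\mathcal B'$, in which $\mathcal A'$ stays idle during $\varepsilon$-moves. It is unambiguous, all three automata have polynomial size, and

$$L(\mathcal A)\subseteq L(\mathcal B)\iff L(\mathcal A')\subseteq L(\mathcal B')\iff L(\mathcal A')=L(\mathcal C).$$

By Theorem 13, the last condition is equivalent to $L(\mathcal A'|_K)=L(\mathcal C|_K)$ for a set $K$ of polynomial size. Theorem 4(3) proves item 1.

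If $\mathcal B$ is a register automaton, then $\mathcal A'|_K$ and $\mathcal C|_K$ are unambiguous finite automata of exponential size. Each bit of their descriptions is computable in polynomial space. Running the algorithm of Theorem 4(4), and recomputing its input bits on demand, takes polynomial space. Universality is an instance of inclusion, and equivalence consists of two inclusions.

The lower bound is the usual simulation of a space-bounded machine by registers (see [5]). A deterministic automaton reads two names from its first letter. If they are equal, it accepts every continuation. Otherwise it uses them as bits, stores the initial configuration of a deterministic polynomial-space Turing machine, and simulates one step for each further letter. A guard of polynomial size expresses this step. All states are final except one, which is entered when the machine accepts. The automaton is universal iff the machine does not accept. So universality, and with it inclusion and equivalence, is PSPACE-hard. ∎

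## 5 Conclusion and Future Work

Names that can only be compared for equality do not affect the decidability of equivalence for deterministic pushdown automata and transducers. A number of names linear in the width reveals every difference between two such machines. Any improved algorithm for the finite-alphabet problem therefore carries over, on an instance that is exponential only in the width. Likewise, by Theorem 13, equivalence of unambiguous PDRA is decidable iff equivalence of unambiguous context-free grammars is.

Two extensions are not covered. If names are linearly ordered, an automaton of constant width can demand an increasing sequence of any prescribed length. If it can require a name to be fresh for the entire history [22], it can similarly demand any prescribed number of distinct names. Theorem 13 fails in both settings, and we leave their deterministic equivalence problems open.
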